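\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{times}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Af}{\mathbb A}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sZ}{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
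\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\aj}{aj}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Matrix factorizations and the rationality of the\\ Hilbert scheme of general curves of genus 15 in $\PP^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the moduli space $\widetilde\sM^4_{15,16}$ of curves of genus $15$ with a $g^4_{16}$ is stably rational, and that the corresponding component of the Hilbert scheme of $\PP^4$ is rational. Schreyer identified this moduli space with a space of matrix factorizations of cubics. We construct the general such factorization from a hyperelliptic curve of genus $3$ and two vector bundles of rank $3$ on it, and show that the construction is birational.
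\end{abstract}

\section*{Introduction}

The moduli space $\sM_g$ is unirational for $g\le 14$ (see \cite{V}), rationally connected for $g=15$ \cite{BV}, and uniruled for $g=16$ \cite{FV}. Stable rationality is a much finer property; for $g\le 10$ see \cite{SR}. This paper is about stable rationality in genus $15$. We work over $\CC$.

Let $\sH$ be the $66$-dimensional component of the Hilbert scheme of curves of degree $16$ and genus $15$ in $\PP^4$ whose members have general moduli. Its quotient by $\PGL_5$ is birational to the universal Brill--Noether variety
$$\sW=\widetilde\sM^4_{15,16},$$
which covers $\sM_{15}$ with degree $6006$. Schreyer \cite{S} proved that $\sW$ is birational to a component of the moduli space of $18\times 18$ matrix factorizations of cubic forms on $\PP^4$. He deduced that $\sW$ is uniruled, and conjectured that its maximal rationally connected quotient is a threefold. We determine the stable birational type of $\sW$.

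\begin{theorem}\label{main}
The moduli space $\sW$ is stably rational. More precisely, $\sW\times\PP^{22}$ is rational.
\end{theorem}

\begin{corollary}\label{hilb}
The Hilbert scheme component $\sH$ is rational. The Severi variety of irreducible plane curves of degree $12$ with $40$ nodes is stably rational.
\end{corollary}

In particular the quotient in Schreyer's conjecture is a point, and $\sM_{15}$ is dominated by a rational variety. The proof rests on the following solution of the equations for Schreyer's matrix factorizations.

\begin{theorem}\label{hyper}
The space $\sW$ is birational to the moduli space $\sY$ of quadruples $(H,\sA,\sB,V)$, where $H$ is a hyperelliptic curve of genus $3$, $\sA$ and $\sB$ are stable bundles on $H$ of rank $3$ and degrees $-4$ and $4$ with $\det\sB\cong\det\sA\otimes\omega_H^2$, and $V\subset\Hom(\sA,\sB)\cong\CC^6$ is a hyperplane. The two bundles are taken up to a common twist by a line bundle.
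\end{theorem}

The count of parameters is $5+16+16+5=42$. The curve of genus $15$ lies in $\PP(V)$. The cubic containing it is the component of $\det\colon V\to H^0(\omega_H^2)$ in the one-dimensional eigenspace of the hyperelliptic involution.

Here is the plan. The curves on a fixed cubic $X$ dominate its intermediate Jacobian, so one has to move $X$. Theorem \ref{hyper} shows that a general factorization extends to a Pfaffian cubic fourfold, and we move $X$ as a hyperplane section. This allows us to mark a rational quartic on $X$ without changing the stable birational type (Section \ref{quartics}). With the quartic we reduce the problem to $12$ points in $\PP^1\times\PP^2\times\PP^2$, then to $6$ points, and finally to Hermitian forms (Section \ref{hermitian}).

Besides \cite{S}, the closest earlier work is that of Li, Lin, Pertusi and Zhao \cite{LLPZ}. For a fixed cubic they prove that the moduli spaces of stable objects in the Kuznetsov component are irreducible, and that for large primitive classes the general Abel--Jacobi fibres are stably birational to each other. They also suggest applications to Hilbert schemes of curves. We use their irreducibility theorem, and we compare moduli spaces through spaces of extensions as they do, following King and Schofield \cite{KS}. The link between Pfaffians, rational quartics and $\Gr(2,6)$ comes from \cite{IM,Ku}. Separating the primes $2$ and $3$ in the last section is in the spirit of \cite{Sc}. The results that we quote from \cite{S} were proved with computer algebra; our arguments need no further machine computation.

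We do not decide whether $\sW$ itself is rational, or whether $\sM_{15}$ is stably rational.

\medskip\noindent{\it Conventions.} We write $\sim$ for birational equivalence. Quotients and moduli spaces are taken up to birational equivalence, and $\PP(V)$ is the space of lines in $V$. Two standard facts are used often. If a linear algebraic group $\Gamma$ acts generically freely on $Z$, and $Z'\to Z$ is an equivariant vector or affine bundle of rank $n$, then $Z'/\Gamma\sim Z/\Gamma\times\Af^n$ (the \emph{no-name lemma}). If two Severi--Brauer varieties have the same Brauer class, then the larger is birational to the product of the smaller with a projective space.

\section{Matrix factorizations}\label{mf}

Let $S=\CC[x_0,\dots,x_4]$, let $X=\{f=0\}$ be a smooth cubic with hyperplane class $h$, and put $S_X=S/f$. Consider the Kuznetsov component
$$\sK=\{N\in D^b(X)\mid H^*(N(-1))=H^*(N(-2))=0\}.$$
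Then $D^b(X)=\langle\sO_X(-1),\sO_X,\sK\rangle$. By Orlov \cite{O}, the functor $\Phi(N)=\bigoplus_{k\ge0}R\Gamma(N(k))$ identifies $\sK$ with the singularity category of graded $S_X$-modules, that is, with the category of graded matrix factorizations of $f$ \cite{E}. Under this identification $\Phi\colon D^b(X)\to\sK$ is right adjoint to the inclusion. We regard graded modules as objects of $\sK$.

Let $\rho=(-1)[1]$, where $(-1)$ is the shift of the grading. Then $\rho^2=(1)$, $\rho^3=[1]$, and the Serre functor is $\rho^5$. Put $\zeta=e^{i\pi/3}$. If $N$ has Hilbert series $p(t)/(1-t)^5$, let $z(N)$ be the value of $p(t)/(3-3t)$ at $t=-\zeta$. This identifies the numerical Grothendieck group of $\sK$ with $\ZZ[\zeta]$, and
\begin{equation}\label{euler}
z(\rho N)=\zeta z(N),\qquad
\chi(N,N')=\tfrac{2}{\sqrt3}\operatorname{Im}\bigl(\zeta^{-1}z(N')\overline{z(N)}\bigr).
\end{equation}
For $x\in X$ we put $P_x=\Phi(\sO_x)=S/I_x\cong\CC[t]$, so $z(P_x)=2\zeta-1$. The duality $N^\vee=R\mathcal Hom(N,\sO_X(1))$ preserves $\sK$. The class
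$$\aj(N)=-c_2(N)\in CH^2(X)/\ZZ h^2$$
is additive in triangles, and $\aj(\rho N)=-\aj(N)$, $\aj(N^\vee)=\aj(N)$. We need the following known results.

\begin{enumerate}
\item[(a)] $\sK$ has a Serre-invariant stability condition \cite{BLMS,PY}, unique up to the action of $\widetilde{\GL}{}_2^+(\mathbb R)$ \cite{FP}. We choose it with central charge $z$, so that $\rho$ adds $1/3$ to phases. The extreme Harder--Narasimhan phases $\phi^\pm$ are semicontinuous in families \cite{BLMNPS}. The objects $P_x$ are stable \cite[\S8]{BBF}, and we normalize their phase to be $1/2$.

\item[(b)] For primitive $v$, the moduli space $M(v)$ of stable objects of class $v$ and phase in $(-1,1]$ is smooth, projective and irreducible of dimension $|v|^2+1$. If this dimension exceeds $5$, then $\aj$ maps $M(v)$ onto a translate of the intermediate Jacobian \cite[Theorem 1.4]{LLPZ}.

\item[(c)] A rank $2$ Ulrich bundle $\sE$ on $X$ is the cokernel of a skew-symmetric $6\times6$ linear matrix with Pfaffian $f$ \cite{B1}. It is determined by $\aj(\sE)$, and these classes fill a dense open subset of a translate of the intermediate Jacobian \cite{Dr,B2}. Moreover $\sE$ is semistable in $\sK$ \cite[\S6]{FP}.
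\end{enumerate}

In (c), the cokernel of the complementary matrix of quadrics is the rank $4$ bundle $E=\rho^{-1}\sE$. It has class $2-2\zeta$ and phase $-1/3$, and $E^\vee\cong E$. Together with the uniqueness in (a), this shows that duality takes stable objects of phase $\phi$ to stable objects of phase $-2/3-\phi$, and that $z(N^\vee)=\zeta^{-2}\overline{z(N)}$.

Call an object \emph{narrow} if its phases lie in $(-1,1]$ and $\phi^+-\phi^-<2/3$. The next lemma is the usual estimate for Harder--Narasimhan strata, as in \cite{DL}.

\begin{lemma}\label{narrow}
Let $v$ be primitive. Stable objects are dense in a versal deformation of a narrow object of class $v$. Hence a family of such objects dominates $M(v)$ if it contains all small deformations of one member, or if it consists of simple objects and has $|v|^2+1$ moduli.
\end{lemma}

\begin{proof}
Let $N$ be the object at a very general point of a component of the base, and suppose that it is not semistable. Cutting its Harder--Narasimhan filtration at the phase $(\phi^++\phi^-)/2$ gives a triangle $N_1\to N\to N_2$. Since $\Ext^2(N',N'')^*=\Hom(\rho N'',N')$, we have $\Ext^2(N_1,N_1)=\Ext^2(N_2,N)=0$. So $\Ext^1(N,N)\to\Ext^1(N_1,N_2)$ is onto, and $\ext^2(N,N)\le\ext^2(N_1,N_2)$.

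The triangle deforms along the reduced component. Its tangent space therefore has codimension at least $\ext^1(N_1,N_2)$ in the Zariski tangent space of the base. By obstruction theory this codimension is at most $\ext^2(N,N)$. As $\Ext^i(N_1,N_2)=0$ for $i\ne1,2$, we get $\chi(N_1,N_2)\ge0$. This contradicts (\ref{euler}), applied to the semistable factors.
\end{proof}

A sheaf $N$ on $X$ has \emph{type $(m,n)$} if it has a resolution on $\PP^4$
$$0\to\sO(-2)^n\xrightarrow{\psi_1}\sO(-1)^{m+n}\xrightarrow{\varphi_1}\sO^m\to N\to0.$$
Then $N\in\sK$ and $z(N)=m+n\zeta$. The matrices $\psi_1,\varphi_1$ are the linear parts of its matrix factorization
\begin{equation}\label{shape}
S(-3)^m\oplus S(-2)^n\xrightarrow{\psi}S(-1)^{m+n}\xrightarrow{\varphi}S^m\oplus S(1)^n .
\end{equation}
Conversely, take a factorization (\ref{shape}) such that $\psi_1$ is injective at some point of $X$. Then $S_X(1)^n$ embeds in $\coker\varphi$, and the quotient defines a sheaf of type $(m,n)$.

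\begin{lemma}\label{type}
Let $N$ have type $(m,n)$ and let $x\in X$.
\begin{enumerate}
\item $\Hom(N,\rho^jP_x)=0$ unless $0\le j\le3$. For $j=3$ its dimension is $\dim\ker\psi_1(x)$. Multiplication $t\colon\Hom(N,P_x)\to\Hom(N,\rho^2P_x)$ is injective.
\item The phases of $N$ lie in $[-1/6,1/6]$. If $N$ is a torsion sheaf, it is semistable of phase $1/6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $\Hom(-,\CC[t])$ to the periodic complex defined by (\ref{shape}). The complex of constant matrices $\varphi(x),\psi(x)$ is exact because $X$ is smooth. Comparing degrees, the only cohomology is $(\coker\varphi_1(x))^*$ for $j=0$, a space of dimension $\rank\varphi(x)$ for $j=1$, the space $(\coker\varphi(x))^*$ for $j=2$, and a space of dimension $\rank\varphi(x)-\rank\varphi_1(x)=\dim\ker\psi_1(x)$ for $j=3$. The map $t$ is the natural inclusion. This proves (1).

Let $N^-$ be the last semistable factor of $N$, and let $T$ be stable with phase in $(\phi^-+\frac13,\phi^-+1]$. Then $\chi(N^-,T)>0$, and the only even Ext group allowed by the phases is $\Hom(N^-,T)$. This group injects into $\Hom(N,T)$, which is therefore nonzero. The Serre dual argument gives $\Hom(N,T)\ne0$ when $T$ has phase in $[\phi^++\frac23,\phi^++\frac43)$.

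Now take $T=\rho^jP_x$, of phase $\frac12+\frac j3$, with $x$ general. The group for $j=3$ is $\Ext^1(N,\sO_x)=0$. So only $j=0,1,2$ occur, and only $j=1,2$ if $N$ is torsion. This gives (2).
\end{proof}

We recall Schreyer's results \cite[Theorems 0.1, 0.2, 2.2 and their proofs]{S}. A general $C\in\sH$ lies on a unique cubic $X$, and $X$ is general. The resolution of $\Gamma_*(\sO_C)$ over $S_X$ gives a matrix factorization. Its transpose has the shape (\ref{shape}) with $(m,n)=(15,3)$, and $\psi_1$ is injective at every point of $X$. So it defines a vector bundle $F_C$ of rank $4$ and type $(15,3)$. A monad recovers $C$ from the factorization, and every small deformation of the factorization comes from a curve. Lemmas \ref{narrow} and \ref{type} now give:

\begin{proposition}\label{schreyer}
For a general cubic $X$, the map $C\mapsto F_C$ is a birational map from the fibre of $\sW$ over $X$ to $M(5+\zeta)$. \qed
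\end{proposition}

\section{Sums of two determinants}\label{dets}

For a $3\times3$ matrix $A$ of linear forms on $\PP^4$, put $\sL_A=\coker(A\colon\sO(-1)^3\to\sO^3)$. Given two such matrices, let
$$f=\det A-\det B,\qquad \Sigma=\{\det A=\det B=0\},\qquad U_{A,B}=\sL_A\otimes\sL_B .$$

\begin{proposition}\label{twodet}
Let $A,B$ be general. Then $f$ is a general cubic, $\Sigma$ is a smooth surface, and $U=U_{A,B}$ is a line bundle on $\Sigma$ of type $(9,9)$ in the following sense: its resolution has the form
$$0\to\sO(-2)^9\to\sO(-1)^{18}\to\sO^9\to U\to 0 .$$
We have $\aj(U)=0$, and $U$ determines the unordered pair $\{A,B\}$ up to row and column operations on each matrix.
\end{proposition}

\begin{proof}
The $2\times2$ minors of $A$ generate the ideal of six points in linearly general position, the nodes of $\det A=0$. Moving $B$ by $\GL_5$, we see that $\Sigma$ is smooth and that the minors of $A$ and $B$ together span all quadrics. So the map $(A,B)\mapsto f$ has surjective differential. The resolution of $U$ is the tensor product of those of $\sL_A$ and $\sL_B$.

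A section of $\sL_A$ vanishes on a cubic scroll in $\PP^4$. Its zero curve $C_A\subset\Sigma$ is the intersection of the scroll with $X$, so its class on $X$ is $3h^2$. Since $U=\sO_\Sigma(C_A+C_B)$, we get $\aj(U)=0$.

Fix $A$ and two rows of $B$. As the third row varies, the functions $\det B/\det A$ are the linear functions of an embedding into affine space of the complement of $\{\det A=0\}$ and a scroll. A general linear function on a smooth variety has nondegenerate critical points with distinct values. Hence every cubic containing $\Sigma$, other than $\det A$ and $\det B$, has at most one node and no other singularity. Such a cubic is not determinantal. So $U$ determines the two hypersurfaces $\det A=0$ and $\det B=0$.

The first of them has a small resolution which is a $\PP^1$-bundle over $\PP^2$, so its class group is generated by $h$ and $\sL_A$. It follows that $A$ and $A^t$ are its only determinantal representations. On $\Sigma$ they give the classes $h\pm D_A$, where $D_A=C_A-h$. We have $D_A^2=D_B^2=-6$ and $D_AD_B=0$, so the four classes $\pm D_A\pm D_B$ are distinct. Thus $U$ distinguishes the four choices.
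\end{proof}

To fix the normalization of classes, note that a resolution with ranks $m$, $m+n$, $n$ has Hilbert numerator $(1-t)(m-nt)$. The value $m+n\zeta$ recorded after the definition of type is thus to be divided by $3$ in the normalization (\ref{euler}), which is the one used throughout:
$$z(F_C)=5+\zeta,\qquad z(U)=3+3\zeta,\qquad z(E)=2-2\zeta .$$
In particular $z(F_C)=z(E)+z(U)$. We shall realize this equality by a pencil of exact sequences.

\section{Constructions}\label{constructions}

Let $Q$ be a smooth or nodal conic, and let $\pi\colon H\to Q$ be a double cover, simply branched at smooth points of $Q$, with involution $\iota$. Write $\pi_*\sO_H=\sO_Q\oplus\sN^{-1}$, and let $y\in H^0(\pi^*\sN)$ be the tautological section. Let $\sA,\sB$ be bundles of rank $3$ on $H$ with $\det\sB\otimes\det\sA^{-1}=\pi^*\sN$, and let $V\subset\Hom(\sA,\sB)$ be a subspace. Since $H^0(\pi^*\sN)=H^0(\sN)\oplus\CC y$, we can write
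$$\det|_V=g+yf,\qquad g\in\Sym^3V^*\otimes H^0(\sN),\quad f\in\Sym^3V^* .$$
Each point of $H$ gives a $3\times3$ matrix of linear forms on $V$. We denote the matrices at the two points over $s\in Q$ by $A_s,B_s$. A space $V$ of dimension $5$ is \emph{regular} if $f$ is smooth and all these matrices have irreducible determinant.

On $\PP(V)\times H$ there is a tautological complex $\sA(-1)\to\sB$. Tensor it with its pullback by $\iota$, push forward by $\pi$, and take the anti-invariant part. With $\sB^\pm$ denoting the eigenbundles of $\pi_*(\sB\otimes\iota^*\sB)$, and likewise for $\sA$, we obtain a complex
\begin{equation}\label{norm}
\sA^+(-2)\to\pi_*(\sA\otimes\iota^*\sB)(-1)\to\sB^-
\end{equation}
of bundles of ranks $9,18,9$ on $\PP(V)\times Q$. The twists in parentheses come from $\PP(V)$.

\begin{lemma}\label{flat}
If $V$ contains a regular subspace, then (\ref{norm}) resolves a sheaf $\sU$ which is flat over $Q$ and annihilated by $f$. Its fibres $U_s$ are torsion sheaves on $\{f=0\}$, and $U_s=U_{A_s,B_s}$ if $s$ is not a branch point.
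\end{lemma}

\begin{proof}
The set $\{f=g_s=0\}$ has codimension $2$, because a smooth cubic threefold is not determinantal. It suffices to show that the fibre of (\ref{norm}) over $s$ is exact outside this set. Then all fibres are resolutions and $\sU$ is flat. As $f$ kills $\sU$ away from the branch points, it kills $\sU$.

Exactness is clear except when $s$ is a branch point and $g_s(x)=0\ne f(x)$. In that case the determinant vanishes simply on $\{x\}\times H$. So there $\sA\to\sB$ is locally homotopy equivalent to $y\colon\sO_H\to\sO_H$, and (\ref{norm}) becomes
$$\sO_H^+\xrightarrow{\ y\ }\sO_H\xrightarrow{\ y(1+\iota)\ }\sO_H^-,$$
which is split exact.
\end{proof}

For smooth $Q$ we write $\langle k\rangle$ for the twist by $\sO_Q(k)$, and $\pr$ for the projection to $\PP(V)$. If there are $w$ branch points, the holomorphic Lefschetz formula gives
\begin{equation}\label{lefschetz}
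\chi(\sB^+\langle k\rangle)-\chi(\sB^-\langle k\rangle)=3w/2,
\end{equation}
and the same for $\sA$.

\medskip\noindent{\bf Genus three.} Let $(H,\sA,\sB)$ be a general triple as in Theorem \ref{hyper}. Here $\pi^*\sN=\omega_H^2$. After a twist, $\sA$ and $\sB$ are general bundles with determinants $\omega_H^{-1}$ and $\omega_H$. Put
$$E=R\pr_*\sU\langle1\rangle,\qquad F=R\pr_*\sU\langle2\rangle .$$

\begin{lemma}\label{six}
If $V$ contains a regular subspace, then $E$ is the cokernel of an injective map $\sO(-2)^6\to\sO^6$.
\end{lemma}

\begin{proof}
We first show that $\Hom(\sA^*,\sB')=0$, where $\sB'=\iota^*\sB\langle1\rangle$ has degree $10$. Fix $\sB'$; the bundle $\sA^*$, of degree $4$, has $16$ moduli. A map of rank $3$ has a cokernel of length $6$ over a divisor in $|3g^1_2|=\PP^3$. These account for at most $3+12$ moduli.

The subbundles of rank $r$ and degree $e$ of a general bundle of rank $3$ and degree $d$ on $H$ form a family of dimension at most $rd-3e-4$. So line quotients of $\sA^*$ have degree at least $3$, while line subbundles of $\sB'$ have degree at most $2$. This excludes rank $1$. In rank $2$, an image $I$ of degree $e$ moves in dimension at most $16-3e$. The kernel $N$ is determined by $\det I$. As $\sA^*$ is simple, $\Hom(I,N)=0$ and $\ext^1(I,N)=3e-4$. This gives at most $11$ moduli, and the claim follows.

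Since $\chi(\sA^*,\sB')=0$, the middle term of (\ref{norm}), twisted by $\langle1\rangle$, has no cohomology on $Q$. The semistable bundles $\sB\otimes\iota^*\sB\langle1\rangle$ and $\sA\otimes\iota^*\sA\langle1\rangle$ have slopes $14/3$ and $-2/3$. By (\ref{lefschetz}), the only remaining cohomology is $h^0(\sB^-\langle1\rangle)=h^1(\sA^+\langle1\rangle)=6$. So $E$ is the cone of a map $\sO(-2)^6\to\sO^6$. This map is injective because $E$ is supported on $f=0$.
\end{proof}

Thus for regular $V$ the sheaf $E$ is a rank $4$ bundle as in Section \ref{mf}, and every $s\in Q$ gives an exact sequence
\begin{equation}\label{pencil}
0\to E\xrightarrow{\ s\ }F\to U_s\to0 .
\end{equation}

\begin{proposition}\label{generic}
For a general triple, $\dim\Hom(\sA,\sB)=6$. For a general hyperplane $V$ and a general $s\in Q$, the space $V$ is regular, $(A_s,B_s)$ is a general pair of matrices, and
$$\Ext^i(E,F)=0\ \ (i\ne0),\qquad \Ext^i(U_s,E)=0\ \ (i\ne1).$$
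\end{proposition}

We prove this by degenerating $H$ to two elliptic curves.

\medskip\noindent{\bf Genus one.} Let $H=T$ be an elliptic curve, let $\sB$ be stable of rank $3$ and degree $2$, and put $\sA=\iota^*\sB^*$. By (\ref{lefschetz}),
$$\Hom(\sA,\sB)=H^0(\sB^+)\oplus H^0(\sB^-)=\CC^9\oplus\CC^3 .$$
The bundle $\sA^*\otimes\sB$ is semistable of slope $4/3$. So it is globally generated, and evaluation at two points is injective. Thus for $x\ne\iota x$ the image of $H^0(\sB^-)$ is a net $\mathfrak n_x\subset\Hom(\sA_x,\sB_x)$.

\begin{lemma}\label{nets}
A general net of $3\times3$ matrices is equivalent to $\mathfrak n_x$ for some $T$ and $x$.
\end{lemma}

\begin{proof}
For $N\in\Pic^0T$ the space $\Hom(N,\sB)$ has dimension $2$. The evaluation $N^{\oplus2}\to\sB$ is a subbundle. Indeed, by stability the saturation of its image would otherwise be stable of rank $2$ and degree $1$, and would admit only one map from $N$.

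The line bundle $N\otimes\iota^*N$ has an invariant trivialization. So $\Lambda^2\Hom(N,\sB)$ gives an element of $H^0(\sB^-)$ with image $N^{\oplus2}$. We obtain an injective morphism $\Pic^0T\to\PP(H^0(\sB^-))=\PP^2$, along which $\mathfrak n_x$ has rank $2$. The cokernel of $\mathfrak n_x$ on $\Pic^0T$ is $M_x=M\otimes\sP_x^{-2}$, where $\sP$ is a Poincar\'e bundle and $M$ does not depend on $x$.

If $\det\mathfrak n_x$ vanished identically, its cokernel would be invertible outside a finite subset of $\PP^2$, and $M_x$ would be pulled back from $\PP^2$. So for general $x$ the determinant defines a cubic curve. It contains a curve of geometric genus $1$, so it is smooth and isomorphic to $T$. The bundles $M_x$ run through all line bundles of their degree. A determinantal representation is determined by its cokernel, so the lemma follows on varying $T$.
\end{proof}

Let $V\subset\Hom(\sA,\sB)$ be regular, and suppose that $V\to H^0(\sB^-)$ is onto. Its kernel is a line $\ell\subset X$. Put $E_\ell=R\pr_*\sU$. The three terms of (\ref{norm}) have cohomology $h^1=3$, $h^0=h^1=1$ and $h^0=3$ on $Q$. As above, $E_\ell$ is the cokernel of an injective map
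$$\sO(-1)\oplus\sO(-2)^3\to\sO^3\oplus\sO(-1).$$
The constant entry is zero. The block $\sO(-1)\to\sO^3$ is the map $V\to H^0(\sB^-)$, and by Serre duality the block $\sO(-2)^3\to\sO(-1)$ is its transpose. Hence $E_\ell$ is a rank $2$ bundle with an exact sequence
\begin{equation}\label{line}
0\to\sO_X(-1)\to(V/\ell)\otimes\sO_X\to E_\ell\to\sO_\ell(-1)\to0 .
\end{equation}
In particular $E_\ell^*=E_\ell(-1)$ and $E_\ell|_\ell=\sO(2)\oplus\sO(-1)$. For $N\in\sK$, the sequence (\ref{line}) gives
\begin{equation}\label{lineext}
\Ext^i(N,E_\ell)=\Ext^i(N,\sO_\ell(-1)),\qquad \Ext^i(E_\ell,N)=\Ext^{1-i}(N,\sO_\ell)^* .
\end{equation}

Let $s=\pi(x)$, and suppose that $\ell$ meets the support of $U_s$ in a set $Z$ of three distinct points. The extension $0\to E_\ell\to R\pr_*\sU\langle1\rangle\to U_s\to0$ has a class
$$e\in\Ext^1(U_s,\sO_\ell(-1))=\Hom(U_s,\sO_Z(2))\cong\CC^3 .$$

\begin{lemma}\label{adj}
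Up to a nonzero scalar, $e$ is induced by $\adj A_s$, viewed as a bilinear form on $\sB_x\otimes\sA_x^*=\sB_x\otimes\sB_{\iota x}$.
\end{lemma}

\begin{proof}
On $\ell\times T$ the tautological map is $\iota$-invariant. So its adjugate is an equivariant map $\sB\otimes\iota^*\sB\to\pi^*\sN(2)$. The anti-invariant part induces $\sU\to\sO_D(2)$, where $D=\{g=0\}\subset\ell\times Q$ has bidegree $(3,2)$. Thus our extension maps to
$$0\to R\pr_*\sO_D(2)\to R\pr_*\sO_D(2)\langle1\rangle\to\sO_Z(2)\to0 .$$
Dividing the first two terms by $\pr_*\sO_{\ell\times Q}(2)$ gives $0\to\sO_\ell(-1)\to\sO_\ell(2)\to\sO_Z(2)\to0$. The induced map $E_\ell\to\sO_\ell(-1)$ is a multiple of the one in (\ref{line}). So $\adj A_s$, which is nonzero at each point of $Z$, is a multiple of $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
Write $M_3$ for the space of $3\times3$ matrices. For $i=1,2$ choose $\alpha_i,\beta_i\in\GL_3$ with $\det\alpha_i\beta_i=1$, and a $2$-dimensional subspace $\ell_i$ of the graph $\{A=\alpha_iB^t\beta_i\}\subset M_3\times M_3$. Require $\ell_1\cap\ell_2=0$, and choose a $5$-dimensional $V\supset\ell_1+\ell_2$. These choices form an irreducible variety.

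A general $V\subset M_3\times M_3$, with two general lines on $X=\{\det A=\det B\}$, occurs in this variety. Indeed, on such a line $A$ and $B^t$ have the same determinant with three distinct roots, so they are equivalent to the same diagonal pencil. Take a general point of the variety. Then $(A,B)$ and the two lines are general, the two graphs are complementary, and the nets $\mathfrak n_i=(A-\alpha_iB^t\beta_i)(V)$ are general.

By Lemma \ref{nets} there are elliptic data $(T_i,\sA_i,\sB_i,x_i)$, with frames at $x_i$ and $\iota x_i$, such that evaluation at these two points identifies $\Hom(\sA_i,\sB_i)$ with
$$\Pi_i=\{(A,B)\mid A-\alpha_iB^t\beta_i\in\mathfrak n_i\}.$$
Glue the curves at $x_1=x_2$ and $\iota x_1=\iota x_2$, and glue the bundles by the frames. We get a double cover $H_0$ of a nodal conic, of arithmetic genus $3$, with bundles $\sA,\sB$ of degrees $-4,4$. The determinant condition holds because $\det\alpha_i\beta_i=1$. Since $\Pi_1+\Pi_2=M_3\times M_3$, we have $H^1(\sA^*\otimes\sB)=0$, and $\Hom(\sA,\sB)=\Pi_1\cap\Pi_2\supset V$ has dimension $6$.

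The space $V$ is regular. Indeed, it is general in each $\Pi_i$, the bundles $\sA_i^*\otimes\sB_i$ are globally generated, and linear matrices on $\PP^4$ with reducible or zero determinant have codimension at least $2$.

Put $F_0=R\pr_*(\sU\otimes\omega_Q^{-1})$ and $U=U_{A,B}$. Restriction to the node gives
$$0\to E_{\ell_1}\oplus E_{\ell_2}\to F_0\to U\to0,$$
with extension classes $e_1,e_2$ as in Lemma \ref{adj}. By (\ref{lineext}), $\Ext^i(U,E_{\ell_j})=0$ for $i\ne1$. We claim that $\Hom(F_0,\sO_{\ell_1})=0$. The space $\Hom(E_{\ell_2},\sO_{\ell_1})$ is spanned by one element $\tau$, given by the linear form vanishing on both lines. So the claim says that
\begin{equation}\label{three}
H^0(\sO_{\ell_1}(1))\oplus\CC\to\Ext^1(U,\sO_{\ell_1})=\CC^3,\qquad(l,c)\mapsto le_1+c\,\tau e_2,
\end{equation}
is injective.

We first check that $\tau e_2\ne0$. The class $e_2$ is a nonzero section of $E_{\ell_2}\otimes U^{-1}(3)$ on $\Sigma$. At a general point $p\in\Sigma$ it spans a line in $E_{\ell_2}(p)=V/(\ell_2+p)$, so it defines a hyperplane containing $\ell_2$ and $p$. If $p\in\ell_1$, then $\tau e_2$ vanishes at $p$ exactly when $\ell_1$ lies in this hyperplane. Now $p$ is a general point of $X$, since $\Sigma$ moves in $X$ by Proposition \ref{twodet}. The six lines through $p$ span the tangent hyperplane, which does not contain $\ell_2$. So $\tau e_2\ne0$ for general $\ell_1$.

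Next we compose $(\alpha_1,\beta_1)$ with an automorphism of the diagonal pencil $A|_{\ell_1}$. By Lemma \ref{adj}, this rescales the three nonzero coordinates of $e_1$ arbitrarily. So $e_1$ is general and (\ref{three}) is injective. By symmetry and (\ref{lineext}), $\Ext^i(E_{\ell_j},F_0)=0$ for $i\ne0$ and $j=1,2$.

Finally, smooth the conic in a family with local equation $uv=t^2$, and take the section $s(t)$ given by $u=v=t$. The branch divisor extends. So do the bundles together with the determinant condition, because deformations of a bundle on a curve with prescribed determinant are unobstructed. The space $V$ extends because $H^1(\sA^*\otimes\sB)=0$. The sequence (\ref{pencil}) for $s(t)$ specializes to the sequence for $F_0$ above, and $(A_{s(t)},B_{s(t)})$ specializes to the general pair $(A,B)$. The stack of triples with smooth $H$ is irreducible, so the proposition follows by semicontinuity.
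\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
Take a general point of $\sY$. By Propositions \ref{twodet} and \ref{generic}, the cubic $X$ is general and $\aj(F)=\aj(E)$. So $(X,F)$ determines $E$, by (c). Since $\chi(E,F)=2$, the pencil (\ref{pencil}) is all of $\Hom(E,F)$. Thus $(X,F)$ determines $Q$ and the sheaves $U_s$. By Proposition \ref{twodet} it determines $\{A_s,B_s\}$ for general $s$, and hence the double cover $H$.

Suppose that $(\sA,\sB)$ and $(\sA',\sB')$ give equivalent matrices at a general point of $H$. The pairs of maps $\sA\to\sA'$, $\sB\to\sB'$ commuting with $V$ form a line subbundle of $\mathcal Hom(\sA,\sA')\oplus\mathcal Hom(\sB,\sB')$. A nonzero morphism between two linear matrices with irreducible determinants is an isomorphism. So by regularity the two pairs differ by a common twist. Therefore $\sY\dashrightarrow\{(X,F)\}$ is generically injective.

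The sequence (\ref{pencil}) does not split, as $\Ext^1(E,F)=0\ne\Ext^1(E,E)$. For general $s$ its class is a nonzero section of a vector bundle on the irreducible surface $\Sigma$. Hence $F$ is torsion-free. An endomorphism of $F$, minus one of its eigenvalues on $\Hom(E,F)$, kills a subsheaf of full rank and so is zero. Thus $F$ is simple. It is narrow by (\ref{pencil}), with phases in $[-1/3,1/6]$.

On a fixed general $X$ we have obtained a family of such sheaves with $42-10=32=|5+\zeta|^2+1$ moduli. By Lemma \ref{narrow} it dominates $M(5+\zeta)$. Proposition \ref{schreyer} completes the proof.
\end{proof}

\section{Rational quartics}\label{quartics}

Let $\sJ$ be the moduli space of pairs $(X,\sE)$ as in (c). Sending $F$ to $\sE=\rho E$ defines a rational map $\sW\dashrightarrow\sJ$, which is dominant by (b). Let $\sV$ be the moduli space of pairs $(X,R)$, where $R\subset X$ is a rational normal quartic.

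We recall how these spaces are related \cite{IM,Ku}. A point of $\sJ$ is a $5$-dimensional space of skew forms on $\CC^6$. Its common isotropic $2$-planes form an irreducible threefold $\Gr(2,6)\cap\PP^9$. Choosing one of them puts the skew matrix in the form
$$\begin{pmatrix}0&N\\-N^t&N'\end{pmatrix},$$
where $N$ is a $2\times4$ matrix. Its minors define a rational normal quartic $R\subset X$. Conversely, $R$ determines $N$, and the entries of $N'$ express $f$ in terms of the minors. The eight linear syzygies among the minors correspond exactly to the changes of basis $N'\mapsto N'+N^tN''-N''^tN$ with $N''$ constant. So $\sV$ is birational to the space of points of $\sJ$ with an isotropic plane. The exact sequence
$$0\to\sO_X(-1)^2\to\sO_X^4\to\sE\to\coker N\to0$$
gives $\aj(\sE)=[R]$. Hence the generic fibre product
$$\sW'=\sW\times_\sJ\sV=\{(X,F,R)\mid\aj(F)=-[R]\}$$
is irreducible of dimension $45$.

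\begin{proposition}\label{mark}
$\sW'\sim\sW\times\PP^3$.
\end{proposition}

\begin{proof}
Let $\sY_0$ be the $37$-dimensional moduli space of triples $(H,\sA,\sB)$, with function field $K$. Apply Lemma \ref{six} to the whole space $V_6=\Hom(\sA,\sB)$. The complementary linear matrix presents a rank $2$ Ulrich sheaf on a cubic fourfold. This fourfold has a smooth hyperplane section, hence isolated singularities, so its class group is $\ZZ h$. The sheaf therefore has a skew form with values in $\sO(2)$, and the matrix can be taken skew-symmetric by \cite[Theorem B]{B1}. We get an embedding $\PP(V_6)\subset\PP(\Lambda^2L^*)$ with $\dim L=6$. On each hyperplane $V$ it restricts to the Pfaffian representation given by $\sE$.

A general $2$-plane in $L$ is isotropic for exactly one hyperplane $V\subset V_6$. So, by Theorem \ref{hyper}, both $\sW$ and $\sW'$ are fibred over $\sY_0$, with geometric fibres $\PP(V_6^*)$ and $\Gr(2,L)$ respectively.

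A general triple has only scalar automorphisms, even up to twist: the finite group generated by $\iota$ and the $3$-torsion line bundles acts faithfully on the moduli space of $\sB$. So $\PP(L)$ and $\PP(V_6^*)$ descend to Severi--Brauer varieties over $K$. A central simple algebra of degree $6$ is a product of algebras of degrees $2$ and $3$. Thus the structure group of $\PP(L)$ reduces to $\PGL_2\times\PGL_3$, acting on $L=\CC^2\otimes\CC^3$. Let $Y$ be the Severi--Brauer surface given by the second factor, and $Y'$ its opposite.

The class of $\PP(V_6^*)$ is twice that of $\PP(L)$, so it is the class of $Y'$. Since $Y'\times\PP^2\sim Y'\times Y\sim\PP^2\times Y$, the generic fibre of $\sW$ is birational to $Y\times\PP^3$.

Sending an element of $\mathfrak{sl}_2\otimes\CC^3\subset\Hom(\CC^2,L)$ to its image gives an equivariant map $\PP(\mathfrak{sl}_2\otimes\CC^3)\dashrightarrow\Gr(2,L)$. It is birational, because the three trace conditions single out one parametrization of a general plane, up to scale. So the generic fibre of $\sW'$ is birational to $Y\times\PP^6$.
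\end{proof}

The bundle $E$ is in general defined only up to a Brauer class over the function field of $\sV$. We use the quartic to replace it by an object defined over that field.

Let $p,p'\in X$ be general, and let $J$ be the ideal generated by the four quadrics through $R\cup\{p,p'\}$. Put $N=(S/J)(1)$. We shall see that $f\in J$, so that $N$ is an object of $\sK$, and we define $W(R,p,p')=\rho N^\vee$.

\begin{lemma}\label{thirteen}
For general $(X,R,p,p')$, the object $W=W(R,p,p')$ is a general point of $M(3-4\zeta)$, and $\aj(W)=-[R]$.
\end{lemma}

\begin{proof}
The quadrics through $R$ map $\PP^4$ birationally onto a quadric in $\PP^5$. So $J$ is generated by four general quadrics $q_1,\dots,q_4\in I_R$. The first three link $R$ to a curve $R'$ with the same Betti numbers. The mapping cone of
$$0\to(S/I_{R'})(-2)\to S/(q_1,q_2,q_3)\to S/J\to0$$
has one cancellation, because $q_4$ is a minimal generator of $I_R/(q_1,q_2,q_3)$. It gives the resolution
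$$S\leftarrow S(-2)^4\leftarrow S(-4)^9\leftarrow S(-5)^8\leftarrow S(-6)^2\leftarrow0 .$$
In particular $J$ has no linear syzygies. So $I_R/J$ has two generators and eight independent linear relations, and equals $(P_p\oplus P_{p'})(-2)$. Hence $f=\sum l_jq_j$ with general linear forms $l_j$. Let $p''$ be their common zero.

Folding the resolution as in \cite{E} gives a factorization (\ref{shape}) for $N$ with $(m,n)=(9,3)$. The matrix $\psi_1$ is block triangular. Its diagonal blocks are $(l_1,\dots,l_4)^t$ and the last map of the resolution. So $\psi_1$ is injective outside $\{p,p',p''\}$, and its kernel at $p$ and at $p'$ has dimension $1$. By Lemma \ref{type} and Serre duality, $N$ is narrow of class $3+\zeta$, and $\dim\Hom(P_x(-1),N)=\dim\ker\psi_1(x)$. Consider the triangle
$$(P_p\oplus P_{p'})(-1)\to N\to I,\qquad I=(S/I_R)(1)=\rho(\sI_{R/X}(2)).$$
It shows that $N$ determines $(R,p,p')$ up to finitely many choices. So the family has $8+6=14=|3+\zeta|^2+1$ moduli.

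An endomorphism of $N$ induces scalars on $P_p$, $P_{p'}$ and $I$. They agree, since the connecting maps are the nonzero maps $\sI_{R/X}(2)\to\sO_p,\sO_{p'}$. Moreover $\Hom(I,P_x(-1))=\Ext^{-1}(\sI_{R/X}(2),\sO_x)=0$, so $\Hom(I,N)=0$. Hence $N$ is simple. By Lemma \ref{narrow} it is general in $M(3+\zeta)$. Since $\aj(N)=[R]$, the lemma follows by duality.
\end{proof}

\begin{proposition}\label{link}
Let $U=U_{A,B}$ be general, and let $W\in M(3-4\zeta)$ be general. Then $\ext^1(U,W)=6$. A general extension $W\to G\to U$ satisfies $\dim\Hom(W,G)=2$, and $G\cong\rho^2F^\vee$ with $F$ general in $M(5+\zeta)$.
\end{proposition}

\begin{proof}
Take a general $F_1\in M(5+\zeta)$ with its pencil (\ref{pencil}), a general $p\in X$, and a general $\xi\colon F_1\to\sO_p$. Put $P=P_p$ and $G=\Phi(\ker\xi)$. There is a triangle
$$P[-1]\xrightarrow{\ \epsilon\ }G\to F_1\xrightarrow{\ \xi\ }P,$$
so $G$ is narrow of class $6-\zeta$.

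We first show that every small deformation of $G$ arises in this way. It is enough to prove that $T_pX\to\Ext^1(P[-1],G)$ is onto. For then $\epsilon$ extends along any first order deformation of $G$ after moving $p$, so the smooth family of triples $(F_1,p,\xi)$ has surjective Kodaira--Spencer map.

The Koszul factorization of $P$ gives
$$\textstyle\bigoplus_j\Hom(P,\rho^jP)=\Lambda^\bullet(T_pX)\otimes\CC[t]/(t^2)$$
as a $\CC[t]$-module, with $T_pX$ in degree $1$ and $t$ in degree $2$. The deformations of $p$ form the hyperplane $t\,T_pX\subset\Ext^1(P,P)$. Under Serre duality its annihilator in $\Hom(P,\rho^2P)$ is $\CC t$. So the cokernel of our map is dual to the space of $\nu\colon G\to\rho^{-1}P$ with $\nu\epsilon\in\CC t$. If $\nu\epsilon=ct$, then $ct\xi=0$, and $c=0$ by Lemma \ref{type}. Then $\nu$ comes from $\Hom(F_1,\rho^{-1}P)$, which is zero by the same lemma. This proves the surjectivity.

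By Lemma \ref{narrow}, $G$ is general in $M(6-\zeta)$. Thus $G=\rho^2F_2^\vee$ with $F_2$ general in $M(5+\zeta)$. Since $\aj(F_2)=\aj(F_1)$, both sheaves have the same associated bundle $E$. For every $x\in X$, the space $\Hom(P_x[-1],G)=\Hom(F_2^\vee,\sO_x)^*$ has dimension $4$. So the $6$-dimensional fibre of $(F_1,p,\xi)\mapsto G$ embeds in a $\PP^3$-bundle over $X$. It follows that $p$ is also general with respect to $F_2$.

Now let $s\colon E\to F_1$ be general, and put $U=U_s$ and $W_0=\Phi(\ker\xi s)$. We have triangles
$$W_0\to E\xrightarrow{\ \xi s\ }P,\qquad W_0\to G\to U .$$
So $W_0$ is narrow of class $3-4\zeta$. As $p$ is not in the support of $U$, we have $\Ext^i(U,W_0)=\Ext^i(U,E)$. By Proposition \ref{generic} this is $\CC^6$ for $i=1$ and zero otherwise. By Serre duality,
$$\Ext^1(W_0,G)^*=\Hom(F_2^\vee,W_0)=\ker\bigl(\Hom(F_2^\vee,E)\xrightarrow{\ \xi s\ }\Hom(F_2^\vee,\sO_p)\bigr).$$
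The space $\Hom(F_2^\vee,E)$ is the transpose of the pencil (\ref{pencil}) for $F_2$. At a general point $p$, only finitely many members of this pencil are singular, and they have corank $1$. So the kernel is nonzero for only finitely many values of $\xi s$ up to scale. But $\xi$ is general, so $\xi s$ moves with $s$. Hence $\Ext^1(W_0,G)=0$.

The groups $\Ext^i(W_0,G)$ with $i\ne0,1$ vanish for reasons of phase, so $\dim\Hom(W_0,G)=\chi(W_0,G)=2$. By Lemma \ref{narrow}, $W_0$ deforms to a general stable object. The extension class deforms with it, and the assertions follow by semicontinuity.
\end{proof}

Let $\sZ$ be the moduli space of triples $(X,U_{A,B},R)$ with $A,B$ general and $R\subset X$ general. It has dimension $33+8=41$. On $R=\PP^1$ the matrices $A,B$ become matrices of binary quartics whose determinants have the same $12$ simple zeros $t_i$. Let $a_i,b_i$ span their left kernels at $t_i$. These data determine $A$ and $B$ up to column operations, and $X$ is the member of the pencil of determinants which contains $R$. Comparing dimensions, we find
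$$\sZ\sim\Sym^{12}(\PP^1\times\PP^2\times\PP^2)/\operatorname{Aut}(\PP^1\times\PP^2\times\PP^2).$$
In particular $\sZ$ is irreducible. The linear relations among the twelve tensors $a_i\otimes b_i$ form the $3$-dimensional space $\ker(H^0(U|_R)^*\to H^0(U)^*)$. Let $\widetilde\sZ\to\sZ$ be its projectivization.

\begin{proposition}\label{twelve}
$\sW'\times\PP^1\sim\widetilde\sZ\times\PP^3$.
\end{proposition}

\begin{proof}
Let $K=\CC(\sV)$. The generic cubic $X_K$ is a divisor of degree $3$ in a form of $\PP^4$, so this form is split. The curve $R_K$ has points of degree $2$, and the secant line through a general one meets $X_K$ in a further, rational point. By Koll\'ar's theorem \cite{Ko}, a smooth cubic threefold with a rational point is unirational. So $X_K(K)$ is dense. By Lemma \ref{thirteen} we can choose $p,p'\in X_K(K)$ such that $W=W(R,p,p')$ satisfies the conclusions of Proposition \ref{link}. This object is defined over $K$.

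The tuples $(X,U,R,[e])$ with $e\in\Ext^1(U,W)$ form an irreducible variety of dimension $46$. Send such a tuple to $(X,F,R,[W\to G])$, where $G=\rho^2F^\vee$ is the extension defined by $e$. We have $\aj(F)=\aj(W)=-[R]$. So the target is the $\PP^1$-bundle $\PP(\Hom(W,G))$ over $\sW'$, which is also irreducible of dimension $46$. The map is injective, since the cone of $W\to G$ recovers $U$ and $[e]$. Hence it is birational.

Both $W$ and $F=F_C$ are defined over $\CC(\sW')$, so the target is birational to $\sW'\times\PP^1$. The source is a Severi--Brauer fibration over $\sZ$ of relative dimension $5$. It has the same Brauer class as $\widetilde\sZ$, because the scalar automorphisms of $U$ act on both underlying vector spaces with weight $-1$. So it is birational to $\widetilde\sZ\times\PP^3$.
\end{proof}

\section{Hermitian forms}\label{hermitian}

Let $\sR$ be the $36$-dimensional variety of unordered $6$-tuples of pairs $(t_i,r_i)$, where $t_i\in\PP^1$ and $r_i$ is a $3\times3$ matrix of rank $1$. Put
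$$\Gamma_0=\langle\sigma\rangle\times\PGL_2,\qquad\Gamma_1=(\GL_3\times\GL_3)\rtimes\Gamma_0 .$$
Here $\sigma$ transposes the $r_i$, the group $\PGL_2$ moves the $t_i$, and $(p,q)$ acts by $r\mapsto prq^t$. Modulo the scalars $(c,c^{-1})$, the action of $\Gamma_1$ is generically free. Indeed, a general binary sextic has no automorphisms, and the images and coimages of the $r_i$ are two general, inequivalent configurations of six points in a plane.

\begin{proposition}\label{invert}
$\widetilde\sZ\sim\sR/\Gamma_1\times\Af^{27}$.
\end{proposition}

\begin{proof}
A relation $\sum\lambda_ib_ia_i^t=0$ is the same as a matrix of rational $1$-forms
$$\Omega=\sum_{i=1}^{12}\lambda_ib_ia_i^t\,\frac{dt}{t-t_i}$$
which is regular outside the $t_i$. These $\Omega$ form a variety of dimension $63$, whose quotient by $\Gamma_1$ is $\widetilde\sZ$. The product $A'=\Omega A$ has no poles, so it is a matrix of binary quadrics. All pairs $(A,A')$ modulo $\GL_3$ have $45+27-9=63$ parameters, so $A'$ is general.

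Hence $\Omega^{-1}=AA'^{-1}$ is a matrix of rational vector fields with six simple poles and polar parts of rank $1$. Such matrices form an affine bundle of rank $27$ over the $36$-dimensional space of polar parts. By dimension, inversion is birational onto this bundle. The space of polar parts is equivariantly birational to $\sR$: as $\PGL_2$ acts generically freely on the configurations, the tangent lines at the six points can be trivialized equivariantly. Now apply the no-name lemma.
\end{proof}

\begin{proposition}\label{last}
The variety $\sR/\Gamma_1\times\Af^{48}$ is rational.
\end{proposition}

\begin{proof}
{\it Step 1: the quotient $\sR/\Gamma_0$ is rational.} A general matrix of rank $1$ is determined by its first row and column, on which $\sigma$ acts linearly. So $\sR$ is birationally an equivariant vector bundle over $\Sym^6\PP^1$. It descends to a vector bundle over $\Sym^6\PP^1/\PGL_2\sim\sM_2$, which is rational \cite{Ig}. The quotient of a vector space by a linear involution is rational.

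\smallskip
{\it Step 2: a Gale transform.} Give $\CC^3\otimes\CC^2$ the product of the standard symmetric form and the determinant, and let $\dagger$ denote the adjoint. Let
$$\sG=\{(k,k',g,\bar g)\in\GL_3^2\times\GL_6^2\mid\bar g^\dagger k'g=k\}.$$
The group $\GL_3^4\rtimes\Gamma_0$ acts on $\sG$. An element $(p,q,p',q')$ acts by
$$(k,k',g,\bar g)\mapsto(q^{-t}kp^{-1},\ q'^{-t}k'p'^{-1},\ p'gp^{-1},\ q'\bar gq^{-1}),$$
the involution $\sigma$ gives $(k^t,k'^t,\bar g,g)$, and $\PGL_2$ conjugates $g$ and $\bar g$.

Given a general point of $\sR$, write $r_i=a_ib_i^t$. Choose spanning families $a_i',b_i'\in\CC^3$ with $\sum a_i'b_i^t=0=\sum a_ib_i'^t$. They are unique up to $(p',q')$. Define
$$k^{-1}=\sum a_ib_i^t,\quad k'^{-1}=-\sum a_i'b_i'^t,\quad g(a_i\otimes t_i)=a_i'\otimes t_i,\quad\bar g(b_i\otimes t_i)=b_i'\otimes t_i .$$
Then $b_j^tka_i-b_j'^tk'a_i'=\delta_{ij}$, and multiplication by $\det(t_j,t_i)$ gives $\bar g^\dagger k'g=k$.

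Conversely, the $t_i$ are the six points $t$ for which $g(\CC^3\otimes t)$ meets $\CC^3\otimes t$. So $g$ determines the vectors $(a_i,a_i')$ up to scale, and the $(b_i,b_i')$ form the dual basis. Comparing dimensions, $\sR$ is equivariantly birational to the quotient of $\sG$ by all $(p',q')$.

Apply the no-name lemma to $\sG\times M_3\times M_3$, where the extra matrices transform as $(c,\bar c)\mapsto(p'cp^{-1},q'\bar cq^{-1})$ and are exchanged by $\sigma$. Normalizing $c=\bar c=1$ gives
\begin{equation}\label{eighteen}
\sG/\Gamma_0\sim\sR/\Gamma_0\times\Af^{18},\qquad\sG/\Gamma_1\sim\sR/\Gamma_1\times\Af^{18},
\end{equation}
where $\Gamma_1$ acts on $\sG$ with $p'=p$ and $q'=q$. By Step 1, $\sG/\Gamma_0$ is rational.

\smallskip
{\it Step 3: two families.} Using $\Gamma_1$ we can make $k=1$ and $k'=x$ diagonal. This reduces the group to
$$\Gamma_2=(T\rtimes(S_3\times\langle\sigma\rangle))\times\PGL_2 .$$
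Here $T\rtimes S_3$ is the group of monomial matrices $p$ modulo scalars, and $q=p^{-t}$. Let $m$ range over the $3\times3$ matrices with zero diagonal. Let $p$ act on $m$ by conjugation and $\sigma$ by transposition. The invariants of $T$ are
$$u=\diag(m_{23}m_{32},\,m_{13}m_{31},\,m_{12}m_{21}),\qquad w=m_{12}m_{23}m_{31},\qquad\bar w=m_{21}m_{32}m_{13},$$
with $w\bar w=\det u$. They show that $\Gamma_2/\PGL_2$ acts generically freely on the matrices $m$. Define
$$\sI=\{(x,m,g,\bar g)\mid\bar g^\dagger xg=1\},\qquad\sI'=\{(x,m,g,\bar g)\mid\bar g^\dagger u^{-1}xg=u^{-1}\}.$$
On $\sI$ the group $\Gamma_2$ acts as above. On $\sI'$ it acts in the same way, except that $T$ fixes $g$ and $\bar g$. By (\ref{eighteen}) and the no-name lemma,
\begin{equation}\label{twisted}
\sI/\Gamma_2\sim\sR/\Gamma_1\times\Af^{24}.
\end{equation}

We claim that $\sI'/\Gamma_2\times\Af^{11}$ is rational. Let $\sD\subset\sG$ be the locus where $k,k'$ are diagonal, and let $\sD^0\subset\sD$ be given by $\operatorname{tr}k^{-1}=1$. The group $S_3\times\Gamma_0$ acts generically freely on $\sD^0$, and $\sD\sim\sD^0\times\Af^1$. Write $u=cu_0$ with $\operatorname{tr}u_0=1$, and $(w,\bar w)=c(w_0,\bar w_0)$. Then $c=w_0\bar w_0/\det u_0$. So $\sI'/T\sim\sD^0\times\Af^2$, with a linear action on $\Af^2$. Thus
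$$\sI'/\Gamma_2\sim\sD/(S_3\times\Gamma_0)\times\Af^1 .$$
A general pair $(k,k')$ is diagonalized by a pair $(p,q)$ of matrices fixing the vector $(1,1,1)^t$, and this pair is unique up to $S_3$. Such pairs form an open subset of $\Af^{12}$. Hence $\sG/\Gamma_0\sim\sD/(S_3\times\Gamma_0)\times\Af^{12}$, which proves the claim.

\smallskip
{\it Step 4: comparison of the two families.} Let $\GL_2^3$ act on both $\sI$ and $\sI'$ through block diagonal matrices $\gamma$, by
$$(x,m,g,\bar g)\mapsto\bigl(x(\gamma^\dagger\gamma)^{-1},\,m,\,\gamma g,\,\gamma\bar g\bigr).$$
Here $\gamma^\dagger\gamma$ is the diagonal matrix of the three determinants. The group $\Gamma_3=\GL_2^3\rtimes\Gamma_2$ acts generically freely on both spaces. Indeed, an element fixing a general $m$ lies in $\GL_2^3\rtimes\PGL_2$. If it also fixes $g$, its component in $\PGL_2$ preserves three general $2$-planes of $\CC^3\otimes\CC^2$, so it is trivial.

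The forms of $\GL_2^3$ which occur are unit groups of separable algebras. By Hilbert's Theorem 90, every $\Gamma_3$-torsor over a field therefore reduces to $\Gamma_2$, and
\begin{equation}\label{cut}
\sI/\Gamma_2\sim\sI/\Gamma_3\times\Af^{12},\qquad\sI'/\Gamma_2\sim\sI'/\Gamma_3\times\Af^{12}.
\end{equation}

Twist both families by a $\Gamma_2$-torsor over a field $K\supset\CC$. Let $I,I'$ be their fibres over a $K$-point $(x,m)$ with $x$ and $u$ invertible. In each case the pairs $(g,\bar g)$ form a separable $K$-algebra with the involution $(g,\bar g)\mapsto(\bar g^\dagger,g^\dagger)$. So each of $I,I'$ is the variety of isometries between two Hermitian forms over such an algebra. It is a torsor under a unitary group of dimension $36$. If it has a $K$-point, it is rational by the Cayley transform. By the theorem of Bayer-Fluckiger and Lenstra \cite{BL}, it has a $K$-point as soon as it has a point over an extension of odd degree.

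Put
$$d=\diag(1,\,m_{13}/m_{23},\,m_{12}/m_{32}),\qquad\bar d=\diag(1,\,m_{31}/m_{32},\,m_{21}/m_{23}).$$
Then $d\bar d$ is a scalar multiple of $u$. So $(g,\bar g)\mapsto(dgd^{-1},\bar d\bar g\bar d^{-1})$ is an isomorphism from $\sI$ to $\sI'$ over the points $(x,m)$. It is equivariant for $T$, $\sigma$, $\PGL_2$ and the transposition $(23)$, that is, for a subgroup of index $3$ in $\Gamma_2$. Hence $I$ and $I'$ become isomorphic over an extension of degree $1$ or $3$. So if one of them has a $K$-point, both are rational.

Let $\sI''$ be the fibre product of $\sI$ and $\sI'$ over the space of pairs $(x,m)$. By what we have just proved, the generic fibres of both projections of $\sI''/\Gamma_3$ are rational. Thus
$$\sI/\Gamma_3\times\Af^{36}\sim\sI''/\Gamma_3\sim\sI'/\Gamma_3\times\Af^{36}.$$
By (\ref{cut}), this says that $\sI/\Gamma_2\times\Af^{24}\sim\sI'/\Gamma_2\times\Af^{24}$. The right side is rational by Step 3, and (\ref{twisted}) completes the proof.
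\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{mark}, \ref{twelve} and \ref{invert},
$$\sW\times\PP^4\sim\sW'\times\PP^1\sim\widetilde\sZ\times\PP^3\sim\sR/\Gamma_1\times\Af^{30}.$$
Multiply by $\Af^{18}$ and apply Proposition \ref{last}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hilb}]
Generically, $\sH\dashrightarrow\sW$ is the $\PGL_5$-torsor of frames of the ambient space of the curve. This form of $\PP^4$ over $\CC(\sW)$ contains a cubic hypersurface, so it is split. Hence $\sH\sim\sW\times\PP^{24}$, which is rational.

It follows also that $\sO_C(1)$ is defined over $\CC(\sW)$. The Severi variety is irreducible \cite{H}, and is generically the torsor of projective frames of $H^0(\omega_C(-1))$. So it is birational to $\sW\times\PP^8$.
\end{proof}

\begin{remark}
There is no reason to expect that the number $22$ is optimal. The geometric part of the proof costs only a factor $\PP^4$, and the remaining $18$ dimensions are used in Proposition \ref{last}. If $\sR/\Gamma_1\times\Af^{34}$ is rational, then so is the Severi variety. Proving that $\sW$ itself is rational would also require removing the auxiliary choices in Section \ref{quartics}.
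\end{remark}

\end{document}
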